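\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}

\begin{document}

\title{Stability of Segre's theorem and sets without tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Segre's theorem is stable: for $p$ a large prime, a set of about $p$ points in $PG(2,p)$ with at most $cp^2$ collinear triples lies almost entirely on a conic. This yields an inverse theorem for planar Kakeya sets, and shows that almost all arcs in $PG(2,p)$ lie on conics. We also show that, for every odd $q$, a set without tangents in $PG(2,q)$ has at least $6(q+2)/5$ points. Earlier lower bounds were of the form $(1+o(1))q$.
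\end{abstract}

\section{Introduction}

Let $PG(2,q)$ be the projective plane over the field $\F_q$. An \textit{arc} is a set of points with no three on a line. The basic example is a conic, by which we always mean a nondegenerate one.

In 1955, Segre \cite{Segre55} proved that for odd $q$ every arc of $q+1$ points is a conic. He later showed that the arc lies on a conic even if it is short of this size by a small multiple of $\sqrt q$ \cite{Segre67}. For prime $q$, Voloch \cite{Voloch} showed that $44q/45+O(1)$ points are enough. See Ball and Lavrauw \cite{BL} for more recent bounds.

These results let the arc be smaller, but they do not let it contain collinear triples. Deleting a point from each triple handles only $O(q)$ triples, and this is also the range treated by Ball and Csajb\'ok \cite{BC}. On the other hand, $q$ random points span about $q^2/6$ collinear triples. The stability problem is to decide how many triples can be allowed before the conic disappears.

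In this paper we solve this problem, up to a constant factor, when $q$ is a prime or an odd square. We then apply the result and its proof to several other questions about planes of odd order. Throughout, implied constants are absolute, and $o(1)$ refers to $q\to\infty$.

\subsection{Stability: Background and our results}

For a set $S$ of $n$ points and a line $\ell$, write $m(\ell)=|S\cap \ell|$. A \textit{tangent} of $S$ is a line with $m(\ell)=1$. Let $\tau(S)$ be the number of tangents, and let
\[\sigma(S)=\sum_{m(\ell)\ge3}\binom{m(\ell)-1}{2}.\]
Then $\sigma(S)$ is at most the number of collinear triples in $S$. Since $\sum m(\ell)=n(q+1)$ and $\sum m(\ell)(m(\ell)-1)=n(n-1)$, we have
\begin{equation}\label{eq:count}
2\sigma(S)\ \le \sum_{m(\ell)\ge 3}m(\ell)(m(\ell)-2)\ =\ \tau(S)+n(n-q-2)\ \le\ 3\sigma(S).
\end{equation}
Our main result is the following.

\begin{theorem}\label{th:main}
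There is a constant $c>0$ such that the following holds for every odd prime power $q>1/c$. Let $S\subset PG(2,q)$ satisfy $|S|\ge(1-c)q$ and $\sigma(S)\le cq^2$. If $q$ is not prime, assume also that $\tau(S)\le cq^{3/2}$. Then some conic contains all but at most $3\sigma(S)/q$ points of $S$.
\end{theorem}

By (\ref{eq:count}), a set of $q+1$ points is close to a conic as soon as $\sigma(S)$ is a small multiple of $q^2$ for $q$ prime, or of $q^{3/2}$ for general odd $q$. Section \ref{sec:examples} shows that the first exponent is optimal, and that the second is optimal for square $q$.

We briefly describe the proof. In the dual plane, $S$ is a set of lines. For an arc, Segre attaches a polynomial to each line and shows that the squares of these polynomials are restrictions of a single plane curve of low degree. When three or more lines are concurrent, the polynomials become rational functions, as in \cite{BC}. Their poles prevent us from assembling them into a curve.

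To remove the poles we use an idea of Lund, Saraf and Wolf \cite{LSW}. Refining the method of multiplicities of Saraf and Sudan \cite{SS}, they interpolate a polynomial whose multiplicity of vanishing changes from point to point. They choose these multiplicities at random, so that the average along each line is a prescribed fraction. We let the geometry choose them: a point on $m\ge3$ lines gets multiplicity $2(m-2)$, and all other points get multiplicity $0$. Some multiplicities may be of order $\sqrt{\sigma}$, but their average over the plane is a small fraction of $1$, and the polynomial has degree only $O(\sqrt\sigma)$.

This produces a rational function on the plane that takes the place of Segre's curve. Our remaining task is to show that its squarefree part has many rational points. After that we can finish as Segre and Voloch do.

Theorem \ref{th:main} is proved in Section \ref{sec:main}.

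\subsection{Sets without tangents: Background and our results}

Let $u_q$ be the minimum size of a nonempty set in $PG(2,q)$ with no tangents. Looking at the lines through one point gives $u_q\ge q+2$, and hyperovals attain this for even $q$. The symmetric difference of two lines gives $u_q\le 2q$.

For odd $q$, Blokhuis, Seress and Wilbrink \cite{BSW} proved in 1991 that $u_q\ge q+\frac14\sqrt{2q}+2$, using Segre's method. To our knowledge, no bound of the form $(1+c)q$ has been proved since; see \cite{VdV} for an account of the problem. We show that $u_q-q$ grows linearly.

\begin{theorem}\label{th:tangents}
For every odd prime power $q$, we have $u_q\ge \frac65(q+2)$.
\end{theorem}

The proof is in Section \ref{sec:tangents}.

\subsubsection{A conjecture on the constant}

We do not determine the best constant in Theorem \ref{th:tangents}. The values $u_3,u_5,u_7,u_9,u_{11}$ are $6,10,12,15,18$, and there are examples of size $3(q+1)/2$ whenever $q$ is a power of $3$ (see \cite{VdV}). This suggests the following statement, which we cannot prove.

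\begin{conjecture}
For every odd prime power $q$, we have $u_q\ge\frac32(q+1)$.
\end{conjecture}

\subsection{Kakeya sets, odd secants and arcs: Background and our results}

A minimal \textit{Kakeya set} in $\F_q^2$ is a union of $q+1$ lines, one in each direction. For odd $q$, Blokhuis and Mazzocca \cite{BM} showed that such a set has at least $\binom{q+1}2+\frac{q-1}2$ points, and they described the extremal sets. The next few sizes were classified for even $q$ in \cite{BDMS}. We describe Kakeya sets far above the minimum.

\begin{theorem}\label{th:kakeya}
There is a constant $c'>0$ such that the following holds for all odd $q>1/c'$. Let $q+1$ lines of $\F_q^2$ with distinct directions cover $\binom{q+1}2+e$ points. Suppose that $e\le c'q^{3/2}$, or that $q$ is prime and $e\le c'q^2$. Then all but at most $3e/q$ of the lines are tangent to one parabola.
\end{theorem}

An \textit{odd secant} of $S$ is a line with $m(\ell)$ odd. Balister, Bollob\'as, F\"uredi and Thompson \cite{BBFT} conjectured that, for odd $q$, any $q+2$ points have at least $2q-2$ odd secants. Ball and Csajb\'ok \cite{BC} proved the bound $2q-O(1)$. We prove the conjecture for large $q$.

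\begin{theorem}\label{th:odd}
For all sufficiently large odd $q$, a set of $q+2$ points in $PG(2,q)$ has at least $2q-2$ odd secants. Equality holds exactly for a conic together with an external point.
\end{theorem}

Finally, Bhowmick and Roche-Newton \cite{BRN} showed that $\F_q^2$ contains $2^{(1+o(1))q}$ arcs. In projective planes of prime order we obtain an asymptotic formula and the typical structure.

\begin{theorem}\label{th:counting}
For $p$ prime, the number of arcs in $PG(2,p)$ is $(1+o(1))\,p^5\,2^{p+1}$. All but a $2^{-\Omega(p)}$ fraction of them lie on conics.
\end{theorem}

These three theorems are proved in Sections \ref{sec:kakeya}, \ref{sec:odd} and \ref{sec:counting}.

\section{Sets with few collinear triples}\label{sec:main}

This section contains the proof of Theorem \ref{th:main}.

\subsection{Preliminary Results and Lemmas}

We work in the dual plane, with $q$ odd. Thus $\cL$ denotes a set of $n$ lines defined over $\F_q$, and $m(P)$ is the number of them through a point $P$. We allow points over $\overline{\F}_q$, and call a point \textit{rational} if it is defined over $\F_q$. A point with $m(P)\ge2$ is rational. We call it a \textit{double point} if $m(P)=2$, and a \textit{rich point} if $m(P)\ge3$. Now $\sigma(\cL)$ is the sum of $\binom{m(P)-1}2$ over the rich points, and $\tau(\cL)$ counts the rational points with $m(P)=1$.

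A \textit{form} is a homogeneous polynomial, and we use the same letter for a form and its curve. We write $\mult_PU$ for the multiplicity of $U$ at $P$, and $I_P(U,V)$ for intersection multiplicity. A line $\ell$ is \textit{tangent to $U$ at $P$} if $I_P(U,\ell)>\mult_PU$. There are at most $\mult_PU$ such lines. Besides B\'ezout's theorem, we use the following known facts.

\begin{fact}[see \cite{Fulton}]\label{f:sing}
A squarefree form $H$ of degree $h$ satisfies $\sum_P\mu_P(\mu_P-1)\le h(h-1)$, where $\mu_P=\mult_PH$.
\end{fact}

\begin{fact}\label{f:points}
Let $Z$ be an absolutely irreducible plane curve of degree $z$ over $\F_q$, with $N$ nonsingular rational points.
\begin{enumerate}
\item (Hasse--Weil) $N\le q+1+(z-1)(z-2)\sqrt q$.
\item (St\"ohr--Voloch \cite{SV}, see \cite{Voloch}) If $q$ is prime and $3\le z<q/2$, then $N\le\frac25z(q+5z-10)$.
\end{enumerate}
\end{fact}

The second bound is the St\"ohr--Voloch bound for the linear series cut out by conics. This series is Frobenius classical because its degree $2z$ is less than the characteristic.

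\begin{fact}\label{f:conic}
The tangents of a conic form a conic in the dual plane. A rational point off a conic lies on $(q-1)/2$ or $(q+1)/2$ of its $2$-secants, and is called external or internal accordingly.
\end{fact}

Identify each line $\ell$ with a fixed vector of coefficients in $\F_q^3$, so that $\ell(x)=\ell\cdot x$. Let $x^{(q)}$ be the coordinatewise $q$th power of $x$. If $u,v$ is a basis over $\F_q$ of the subspace $\ell\cdot x=0$, and $x=au+bv$, then
\[x\times x^{(q)}=(ab^q-a^qb)\,u\times v .\]
The vector $u\times v$ is a nonzero multiple of $\ell$. Hence $x\times x^{(q)}=\Pi_\ell(x)\,\ell$, where $\Pi_\ell$ is a form of degree $q+1$ on $\ell$ with a simple zero at each rational point. For $\ell\in\cL$, define
\[T_\ell=\frac{\Pi_\ell}{\prod_{\ell'\in\cL\setminus\{\ell\}}\ell'} .\]
This is a homogeneous rational function on $\ell$ of degree $q+2-n$.

The next lemma is a version of Segre's lemma of tangents; compare \cite{BL,BC}. Functions of equal degree are compared at the same representative vector.

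\begin{lemma}\label{le:segre}
The function $T_\ell$ has order $2-m(P)$ at each rational point $P$ of $\ell$, and has no other zeros or poles. If $\ell,\ell'\in\cL$ meet in a double point $P$, then $T_\ell(P)=-T_{\ell'}(P)$.
\end{lemma}

\begin{proof}
The first claim follows from the definition. For the second, represent $P$ by $u=\ell\times\ell'$, and extend $u$ to a basis $u,v$ as above. Then $u\times v=-(\ell'\cdot v)\,\ell$. At $x=u+bv$ we get
\[\Pi_\ell(x)=(b-b^q)(\ell'\cdot v),\qquad \ell'(x)=b\,(\ell'\cdot v).\]
So $\Pi_\ell/\ell'$ equals $1$ at $u$. By symmetry, $\Pi_{\ell'}/\ell$ equals $1$ at $\ell'\times\ell=-u$. It has odd degree $q$, so it equals $-1$ at $u$. The other factors in the denominators of $T_\ell$ and $T_{\ell'}$ are the same, and they do not vanish at $u$.
\end{proof}

We also need to extend forms from the lines to the plane.

\begin{lemma}\label{le:glue}
For each $\ell\in\cL$, let $f_\ell$ be a form of degree $d$ on $\ell$, defined over $\F_q$ and possibly zero. Suppose that the two forms at each double point take the same value there, and that $f_\ell$ vanishes to order at least $m(P)-1$ at each rich point $P$ of $\ell$. Then there is a form $F$ of degree $d$ over $\F_q$ with $F|_\ell=f_\ell$ for all $\ell\in\cL$.
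\end{lemma}

\begin{proof}
Number the lines $\ell_1,\dots,\ell_n$, and suppose that $F$ has the required restrictions to $\ell_1,\dots,\ell_{k-1}$. Let $P\in\ell_k$ lie on exactly $j\ge1$ of these earlier lines. We claim that $f_{\ell_k}-F|_{\ell_k}$ vanishes to order at least $j$ at $P$.

If $P$ is a double point, this is the first hypothesis. If $P$ is rich, then $j\le m(P)-1$, so $F$ vanishes to order at least $j$ along $j$ distinct lines through $P$. If $\mult_PF<j$, all these lines would be tangent to $F$, which is impossible. So both $F|_{\ell_k}$ and $f_{\ell_k}$ vanish to order at least $j$, proving the claim.

It follows that $f_{\ell_k}-F|_{\ell_k}$ is divisible on $\ell_k$ by $\ell_1\cdots\ell_{k-1}$. Adding a suitable multiple of this product to $F$ corrects it on $\ell_k$ and does not change it on the earlier lines.
\end{proof}

Our last preliminary lemma controls high orders of contact.

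\begin{lemma}\label{le:local}
Let $U,V$ be coprime forms with $U$ squarefree, and let $r\ge0$. Let $\ell_1,\dots,\ell_m$ be distinct lines through $P$, none dividing $UV$, such that $I_P(U,\ell_j)\le I_P(V,\ell_j)+r$ for all $j$. Then
\[\sum_j I_P(U,\ell_j)\le (m+r)\mult_PU+I_P(U,V).\]
\end{lemma}

\begin{proof}
Let $\gamma$ be a branch of $U$ at $P$, of multiplicity $e_\gamma\ge1$. All the lines have order $e_\gamma$ on $\gamma$, with at most one exception $\ell$. In local coordinates at $P$ in which $\ell$ is $y=0$, write $V=yV_1+x^bV_2$ with $b=I_P(V,\ell)$. Then $\ord_\gamma V\ge\min(\ord_\gamma\ell,b)$. Also $\ord_\gamma\ell\le I_P(U,\ell)\le b+r$. Therefore $\ord_\gamma\ell\le\ord_\gamma V+r$, and in all cases
\[\sum_j\ord_\gamma\ell_j\le (m+r)e_\gamma+\ord_\gamma V.\]
Summing over the branches gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Let $\cL_0$ be the set of lines dual to $S$, and put $n_0=|S|$ and $\sigma=\sigma(S)$. We write $\delta=\sqrt c$, and take $c$ small enough for all the estimates below. Let $g=\lfloor\sqrt{8\sigma}\rfloor$, so that $g=O(\delta q)$.

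The first step is the interpolation with varying multiplicities.

\begin{lemma}\label{le:rational}
There are a set $\cL\subseteq\cL_0$ omitting at most $g$ lines, and coprime forms $A,B$ over $\F_q$ with $\deg A+\deg B=O(\delta q)$, such that the following holds. Each $\ell\in\cL$ does not divide $AB$, and $A/B=T_\ell^2$ on $\ell$, where $T_\ell$ is defined with respect to $\cL$.
\end{lemma}

\begin{proof}
In this proof, $m(P)$ and $T^0_\ell$ refer to $\cL_0$. Vanishing with multiplicity $2(m-2)$ at a point imposes $\binom{2m-3}2\le4\binom{m-1}2$ linear conditions on a form. Since $\binom{g+2}2>4\sigma$, there is a nonzero form $G$ of degree $g$ over $\F_q$ with
\[\mult_PG\ge2(m(P)-2)\quad\text{at every rich point }P.\]
Let $\cL$ consist of the lines of $\cL_0$ that do not divide $G$. It omits at most $g$ lines, and in particular is nonempty.

By Lemma \ref{le:segre}, $GT^0_\ell$ has no poles on $\ell$. So $f_\ell=(GT_\ell^0)^2$ is a form of degree $2(g+q+2-n_0)=O(\delta q)$, and it is zero exactly when $\ell\notin\cL$. At a rich point it vanishes to order at least $2(m(P)-2)\ge m(P)-1$. At a double point the two forms agree, because squaring removes the sign. Lemma \ref{le:glue} now gives a form $F$ with $F|_\ell=f_\ell$ for all $\ell\in\cL_0$.

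Let $R$ be the product of the lines in $\cL_0\setminus\cL$. For $\ell\in\cL$ we have $T_\ell=RT^0_\ell$, and $\ell$ divides none of $F,G,R$. We may therefore take $A/B$ to be $FR^2/G^2$ in lowest terms.
\end{proof}

From now on, $m(P)$ refers to $\cL$. Put $n=|\cL|\ge(1-O(\delta))q$ and $D=\deg A+\deg B$, and note that $\sigma(\cL)\le\sigma$. By Lemma \ref{le:segre}, for $P\in\ell\in\cL$,
\begin{equation}\label{eq:order}
I_P(A,\ell)-I_P(B,\ell)=\begin{cases}4-2m(P)&\text{if $P$ is rational,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Write $A=H_AA_1^2$ and $B=H_BB_1^2$ over $\F_q$, with $H_A,H_B$ squarefree. Then $H=H_AH_B$ is squarefree, also over $\overline\F_q$. Let $h\le D$ be its degree.

\begin{lemma}\label{le:nonsquare}
The form $H$ is not constant.
\end{lemma}

\begin{proof}
Otherwise $A/B=\Theta^2$ for a rational function $\Theta$ over $\overline\F_q$, and $\Theta|_\ell=\varepsilon_\ell T_\ell$ with $\varepsilon_\ell=\pm1$. Suppose that $\ell,\ell'$ meet in a double point $P\notin A\cap B$. By (\ref{eq:order}), neither $A$ nor $B$ vanishes at $P$, so $\Theta$ has a finite nonzero value there. Lemma \ref{le:segre} then gives $\varepsilon_\ell=-\varepsilon_{\ell'}$.

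Thus two lines of equal sign meet in a rich point, or in a double point of $A\cap B$. Since $\binom m2\le3\binom{m-1}2$ for $m\ge3$, there are at most $3\sigma+D^2=O(\delta^2q^2)$ such pairs. But at least $n(n-2)/4$ pairs have equal signs, a contradiction.
\end{proof}

Call a point of $H$ \textit{good} if it lies on a line of $\cL$, is nonsingular on $H$, and is not in $A\cap B$.

\begin{lemma}\label{le:good}
Each good point $P$ is rational and lies on exactly one line $\ell\in\cL$, and $I_P(H,\ell)=2$. There are at least $0.45hq$ good points.
\end{lemma}

\begin{proof}
By (\ref{eq:order}), $I_P(H,\ell)$ is even for all $P\in\ell\in\cL$. So at a nonsingular point of $H$, every line of $\cL$ through the point is tangent to $H$, and hence $m(P)\le1$.

If $P$ is good, exactly one of $A,B$ vanishes at $P$, so the left side of (\ref{eq:order}) is nonzero. Therefore $P$ is rational, $I_P(A,\ell)=2$ and $I_P(B,\ell)=0$. This gives $I_P(H,\ell)=2$.

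Call the other points of $H$ on lines of $\cL$ \textit{bad}. By B\'ezout's theorem,
\begin{equation}\label{eq:bezout}
hn=2\cdot\#\{\text{good points}\}+\sum_{P\text{ bad}}\ \sum_{\ell\ni P}I_P(H,\ell).
\end{equation}
Put $\mu_P=\mult_PH$ and $J_P=I_P(H_A,B)+I_P(H_B,A)$, so that $\sum_PJ_P\le hD$. By (\ref{eq:order}), we have $|I_P(A,\ell)-I_P(B,\ell)|\le2m(P)$. Hence Lemma \ref{le:local} applies with $r=2m(P)$ to both $(H_A,B)$ and $(H_B,A)$, and gives
\[\sum_{\ell\ni P}I_P(H,\ell)\le3m(P)\mu_P+J_P .\]
We bound the sum of $m(P)\mu_P$ over three kinds of bad points.
\begin{itemize}
\item A nonsingular bad point has $m(P)\mu_P=1$ and lies in $A\cap B$, so $J_P\ge1$. These points contribute at most $hD$.
\item The singular points with $m(P)\le2$ contribute at most $2h^2$, by Fact \ref{f:sing}.
\item Over the singular points with $m(P)\ge3$, we have $\sum m(P)^2\le9\sigma$ and $\sum\mu_P^2\le2h^2$. By Cauchy--Schwarz, they contribute at most $h\sqrt{18\sigma}$.
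\end{itemize}
So the last term of (\ref{eq:bezout}) is $O(h(D+\sqrt\sigma))=O(\delta hq)$, and the number of good points is at least $(1/2-O(\delta))hq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemmas \ref{le:nonsquare} and \ref{le:good}, some absolutely irreducible component $Z$ of $H$, of degree $z$, contains at least $0.45zq$ good points. A good point is rational and lies on only one component, so $Z$ equals its Frobenius conjugate and is defined over $\F_q$. Moreover $Z$ is not a line, since $I_P(Z,\ell)=2$ at a good point. We show that $z=2$.

Suppose that $z\ge3$ and $q$ is prime. Since $z\le D\le q/40$, the second part of Fact \ref{f:points} allows fewer than $0.45zq$ good points, a contradiction.

Suppose that $z\ge3$ and $q$ is not prime. At most $gz$ points of $Z$ lie on lines of $\cL_0\setminus\cL$. Every other good point of $Z$ lies on exactly one line of $\cL_0$. Hence
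\[cq^{3/2}\ge\tau(S)\ge z(0.45q-g)\ge0.4zq,\]
so $z\le2.5c\sqrt q$. The first part of Fact \ref{f:points} now allows at most $q+1+2.5czq\le(1/3+O(c))zq$ good points, again a contradiction.

Thus $Z$ is a conic, and its tangents at the good points are at least $0.9q$ distinct lines of $\cL_0$. In the original plane, some conic $\cQ$ contains at least $0.9q$ points of $S$.

By Fact \ref{f:conic}, each point of $S\setminus\cQ$ lies on at least $(q-1)/2-(0.1q+1)\ge q/3$ lines that contain two points of $S\cap\cQ$. If such a line contains $j$ points of $S\setminus\cQ$, it contributes $\binom{j+1}2\ge j$ to $\sigma$. Therefore $\sigma\ge|S\setminus\cQ|\,q/3$.
\end{proof}

\section{Sets without tangents and other applications}

In Section \ref{sec:tangents} we prove Theorem \ref{th:tangents}, using only Fact \ref{f:sing} and Lemmas \ref{le:segre} and \ref{le:glue}.

In Sections \ref{sec:kakeya}, \ref{sec:odd} and \ref{sec:counting} we deduce Theorems \ref{th:kakeya}, \ref{th:odd} and \ref{th:counting} from Theorem \ref{th:main}.

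In Section \ref{sec:examples} we give examples that limit possible improvements.

\subsection{Proof of Theorem \ref{th:tangents}}\label{sec:tangents}

Let $\cL$ be dual to a nonempty set of $n$ points without tangents, and put $s=n-q-2\ge0$. Every rational point on a line of $\cL$ has $m(P)\ge2$. By Lemma \ref{le:segre}, $E_\ell=1/T_\ell$ is a form of degree $s$ on $\ell$. Its zeros are the rich points, with orders $m(P)-2$. By (\ref{eq:count}),
\begin{equation}\label{eq:rich}
\sum_{P\text{ rich}}m(P)(m(P)-2)=ns.
\end{equation}
Lemma \ref{le:glue} gives a form $\Phi$ with $\Phi|_\ell=E_\ell^2$ for all $\ell\in\cL$. Over $\overline\F_q$, write $\Phi=HK^2$, where $H$ is squarefree of degree $h$.

\begin{lemma}\label{le:weight}
Let $P$ be a point of $H$ on a line of $\cL$. Put $m=m(P)$, $\mu=\mult_PH$ and $w_P=\sum_{\ell\ni P}I_P(H,\ell)$. Then $P$ is rich, and
\[w_P^2\le6\,m(m-2)\,\mu(\mu-1).\]
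\end{lemma}

\begin{proof}
Since $\Phi(P)=0$, the point $P$ is rich. Each of the $m$ lines through it satisfies
\[I_P(H,\ell)+2I_P(K,\ell)=2(m-2).\]
In particular $I_P(H,\ell)$ is even for at least three lines, so $\mu\ge2$.

If none of the lines is tangent to $H$ at $P$, then $w_P=m\mu$. The claim follows from $m\le3(m-2)$ and $\mu\le2(\mu-1)$.

Now suppose that one of them is tangent to $H$, and let $\kappa=\mult_PK$. Then $\mu+2\kappa<2(m-2)$, so each of the $m$ lines is tangent to $H$ or to $K$. This forces $m\le\mu+\kappa$. For every line we get
\[I_P(H,\ell)\le2(m-2)-2\kappa\le2\min(m-2,\mu-2).\]
Since $m\min(m-2,\mu-2)\le\mu(m-2)$, we have both $w_P\le2m(\mu-2)$ and $w_P\le2\mu(m-2)$. Multiplying these bounds gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tangents}]
Suppose first that $h>0$. By B\'ezout's theorem, Lemma \ref{le:weight}, Cauchy--Schwarz, (\ref{eq:rich}) and Fact \ref{f:sing},
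\[nh=\sum_Pw_P\le\sqrt{6\cdot ns\cdot h(h-1)}.\]
Hence $n<6s=6(n-q-2)$, which gives $n>\frac65(q+2)$.

Suppose instead that $h=0$. We may take $H=1$, so that $K|_\ell=\pm E_\ell$ for each $\ell$. By Lemma \ref{le:segre}, the two lines through a double point have opposite signs. Each line has at most $s$ rich points, and so at least $q+1-s$ double points. Thus there are at least $q+1-s$ lines of each sign. The inequality $n\ge2(q+1-s)$ rearranges to $n\ge\frac43q+2$, which is at least $\frac65(q+2)$ for $q\ge3$.
\end{proof}

\subsection{Kakeya sets in the plane}\label{sec:kakeya}

\begin{proof}[Proof of Theorem \ref{th:kakeya}]
Let $\cL$ consist of the $q+1$ given lines and the line at infinity. Every rational point at infinity is a double point. Summing the identity $1=m-\binom m2+\binom{m-1}2$ over the covered affine points shows that their number is $\binom{q+1}2+\sigma(\cL)$. So $\sigma(\cL)=e$, and $\tau(\cL)\le3e$ by (\ref{eq:count}).

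For $c'\le c/3$, Theorem \ref{th:main} gives a conic $Z$ tangent to all but at most $3e/q$ lines of $\cL$. In particular, fewer than $3e/q$ tangents of $Z$ are missing from $\cL$.

Suppose that the line at infinity is not tangent to $Z$. By the dual of Fact \ref{f:conic}, the tangents of $Z$ include at least $(q-1)/2$ disjoint pairs of parallel lines. Each pair has a member missing from $\cL$, which is impossible when $c'$ is small. So $Z$ is a parabola.
\end{proof}

\subsection{Odd secants}\label{sec:odd}

\begin{proof}[Proof of Theorem \ref{th:odd}]
Let $|S|=q+2$, and suppose that $S$ has at most $2q-2$ odd secants. By (\ref{eq:count}), $2\sigma(S)\le\tau(S)<2q$. Theorem \ref{th:main} then gives a conic $\cQ$ with $|S\setminus\cQ|\in\{1,2\}$.

Let $t_3$ be the number of lines with $m(\ell)=3$. By (\ref{eq:count}), $\tau(S)\ge3t_3$, so there are at least $4t_3$ odd secants.

If $|S\setminus\cQ|=2$, then $S$ omits one point of $\cQ$. Each point of $S\setminus\cQ$ lies on at least $(q-1)/2-2$ secants of $\cQ$ that avoid both the omitted point and the other point of $S\setminus\cQ$. So $t_3\ge q-5$, which is too many for large $q$.

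Hence $S$ is $\cQ$ together with one point. In this case $\tau(S)=3t_3$, and there are exactly $4t_3$ odd secants. This is $2q-2$ if the point is external and $2q+2$ if it is internal.
\end{proof}

\subsection{The number of arcs}\label{sec:counting}

We cover all arcs by a small family of sets to which Theorem \ref{th:main} applies. This is the container method \cite{KW,BMS,ST}, which was applied to arcs in \cite{BRN}. We give a direct proof of the form that we need.

As in \cite{LSW}, we use the spectral bound on point--line incidences. In the plane it has the following consequence.

\begin{fact}[see \cite{Haemers}]\label{f:incidence}
If no point of a set $X\subseteq PG(2,q)$ lies on a line of a set $L$, then $|X||L|\le q(q+1)^2$.
\end{fact}

\begin{lemma}\label{le:containers}
There is a family of $2^{o(p)}$ pairs $(W,C)$ of subsets of $PG(2,p)$, with $|W|=O(p^{0.95})$ and $\sigma(C)=O(p^{1.6})$, such that every arc is contained in some $W\cup C$.
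\end{lemma}

\begin{proof}
Let $X$ be an arc. If $|X|<p^{0.95}$, use the pair $(X,\emptyset)$. Otherwise choose $W_0\subseteq X$ of size $\lceil p^{0.95}\rceil$. Let $C_0$ be the set of points that lie on no line joining two points of $W_0$. Then $X\setminus W_0\subseteq C_0$, and $|C_0|=O(p^{1.1})$ by Fact \ref{f:incidence}.

Put $a=\lceil p^{0.2}\rceil$ and $b=\lceil p^{0.5}\rceil$. Start with $C=C_0$, with $W_1=\emptyset$, and with the empty graph on $C$. Repeat the following for as long as possible, making all choices by a fixed rule that does not depend on $X$.
\begin{enumerate}
\item If some vertex $x$ has degree at least $a$, delete it from $C$. If $x\in X$, add $x$ to $W_1$ and delete its neighbours too.
\item Otherwise, if some $x\in C$ is collinear with each of $b$ disjoint pairs in $C\setminus\{x\}$, delete $x$ from $C$. If $x\in X$, add $x$ to $W_1$ and make these pairs edges.
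\end{enumerate}
No edge has both ends in $X$, because $X$ is an arc. So $X\subseteq W\cup C$ at the end, where $W=W_0\cup W_1$. A point $x$ selected in either step lies in $X$ exactly when it ends up in $W_1$. Hence $W_0$ and $W_1$ determine the whole run.

Step 1 adds at most $|C_0|/a$ points to $W_1$. Degrees never exceed $a$, so at most $a|C_0|$ distinct edges ever appear. A pair is made an edge at most twice, since its line has at most two points of $X$. So Step 2 adds at most $2a|C_0|/b$ points to $W_1$. Thus $|W_1|=O(p^{0.9})$, and there are $2^{o(p)}$ possible pairs $(W,C)$.

Finally, let $m(\ell)=|C\cap\ell|$ for the final set $C$. Each $x\in C$ satisfies $\sum_{\ell\ni x}\lfloor(m(\ell)-1)/2\rfloor<b$. Summing over $x$ gives
\[\sum_{m(\ell)\ge3}m(\ell)(m(\ell)-2)\le2b|C|=O(p^{1.6}),\]
and (\ref{eq:count}) gives the bound on $\sigma(C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counting}]
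Fix a pair $(W,C)$ from Lemma \ref{le:containers}. We count the arcs $X\subseteq W\cup C$ that lie on no conic. If $|C|<(1-c)p$, there are at most $2^{(1-c)p+o(p)}$ of them.

Otherwise, Theorem \ref{th:main} gives a conic $\cQ$ containing all but $o(p)$ points of $W\cup C$. There are $2^{o(p)}$ choices for the nonempty set $X\setminus\cQ$. Fix one of its points. The arc has at most one point of $\cQ$ on each secant through this point. By Fact \ref{f:conic}, this leaves at most $3^{(p+3)/2}$ choices for $X\cap\cQ$.

Summing over all pairs, at most $2^{(1-\Omega(1))p}$ arcs lie on no conic. There are $p^5-p^2$ conics, and two of them share at most four points. So $(p^5-p^2)2^{p+1}-O(p^9)$ arcs do lie on conics.
\end{proof}

\subsection{Examples}\label{sec:examples}

For prime $q>3$, the set $\{(1,t,t^3):t\in\F_q\}$ has $q$ points and satisfies $\sigma\le q^2/6$. At most six of its points lie on any conic. So the hypothesis on $\sigma$ in Theorem \ref{th:main} is optimal up to the constant.

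For odd squares $q>9$, there are arcs of $q-\sqrt q+1$ points that are contained in no larger arc \cite{BS,FHT}. Such an arc has $\sigma=0$ and $\tau=q^{3/2}+1$. It has a point off any given conic, so by Fact \ref{f:conic} it shares at most $(q+3)/2$ points with that conic. Thus the hypothesis on $\tau$ is also optimal up to the constant.

Now dualize this arc, and take one of its lines as the line at infinity. Adding one line in each of the $\sqrt q+1$ missing directions gives a Kakeya set with $e=O(q^{3/2})$, in which at most $(1/2+o(1))q$ lines are tangent to any one conic. So the exponent $3/2$ in Theorem \ref{th:kakeya} is optimal for square $q$. By (\ref{eq:count}), the corresponding set of points has $\sigma=O(q^{3/2})$, and deleting one point gives the example of size $q+1$ promised in the introduction.

Finally, $q$ must be odd. If $q$ is an odd power of $2$, then $\{(1,t,t^4):t\in\F_q\}$ is an arc of $q$ points with at most eight points on any conic.

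\begin{thebibliography}{99}

\bibitem{BBFT} P. Balister, B. Bollob\'as, Z. F\"uredi and J. Thompson. Minimal symmetric differences of lines in projective planes. \textit{J. Combin. Des.} 22, 2014.

\bibitem{BC} S. Ball and B. Csajb\'ok. On sets of points with few odd secants. \textit{Combin. Probab. Comput.} 29, 2020.

\bibitem{BL} S. Ball and M. Lavrauw. Planar arcs. \textit{J. Combin. Theory Ser. A} 160, 2018.

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij. Independent sets in hypergraphs. \textit{J. Amer. Math. Soc.} 28, 2015.

\bibitem{BRN} K. Bhowmick and O. Roche-Newton. Counting arcs in $\F_q^2$. \textit{Discrete Comput. Geom.}, 2024.

\bibitem{BDMS} A. Blokhuis, M. De Boeck, F. Mazzocca and L. Storme. The Kakeya problem: a gap in the spectrum and classification of the smallest examples. \textit{Des. Codes Cryptogr.} 72, 2014.

\bibitem{BM} A. Blokhuis and F. Mazzocca. The finite field Kakeya problem. In \textit{Building Bridges}, Springer, 2008.

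\bibitem{BSW} A. Blokhuis, \'A. Seress and H. A. Wilbrink. On sets of points in $PG(2,q)$ without tangents. \textit{Mitt. Math. Sem. Giessen} 201, 1991.

\bibitem{BS} E. Boros and T. Sz\H{o}nyi. On the sharpness of a theorem of B. Segre. \textit{Combinatorica} 6, 1986.

\bibitem{FHT} J. C. Fisher, J. W. P. Hirschfeld and J. A. Thas. Complete arcs in planes of square order. \textit{Ann. Discrete Math.} 30, 1986.

\bibitem{Fulton} W. Fulton. \textit{Algebraic Curves}. Benjamin, 1969.

\bibitem{Haemers} W. H. Haemers. Interlacing eigenvalues and graphs. \textit{Linear Algebra Appl.} 226--228, 1995.

\bibitem{KW} D. J. Kleitman and K. J. Winston. On the number of graphs without 4-cycles. \textit{Discrete Math.} 41, 1982.

\bibitem{LSW} B. Lund, S. Saraf and C. Wolf. Finite field Kakeya and Nikodym sets in three dimensions. \textit{SIAM J. Discrete Math.} 32, 2018.

\bibitem{SS} S. Saraf and M. Sudan. An improved lower bound on the size of Kakeya sets over finite fields. \textit{Anal. PDE} 1, 2008.

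\bibitem{ST} D. Saxton and A. Thomason. Hypergraph containers. \textit{Invent. Math.} 201, 2015.

\bibitem{Segre55} B. Segre. Ovals in a finite projective plane. \textit{Canad. J. Math.} 7, 1955.

\bibitem{Segre67} B. Segre. Introduction to Galois geometries. \textit{Atti Accad. Naz. Lincei Mem.} 8, 1967.

\bibitem{SV} K.-O. St\"ohr and J. F. Voloch. Weierstrass points and curves over finite fields. \textit{Proc. London Math. Soc.} 52, 1986.

\bibitem{VdV} G. Van de Voorde. On sets without tangents and exterior sets of a conic. \textit{Discrete Math.} 311, 2011.

\bibitem{Voloch} J. F. Voloch. Arcs in projective planes over prime fields. \textit{J. Geom.} 38, 1990.

\end{thebibliography}

\end{document}
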